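# The independent spanning tree conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** The independent spanning tree conjecture of Itai, Rodeh and Zehavi asserts that every k-connected graph has k independent spanning trees rooted at any prescribed vertex. It is known for k ≤ 4. We disprove it for every k ≥ 6, even when the root may be chosen freely. Our smallest counterexample is an explicit 6-connected graph on 175 vertices. The proof is elementary and uses no computation.

## 1. Introduction

Graphs are finite, simple and undirected. Spanning trees T₁, …, T_k of a graph are *independent with root r* if, for every vertex v ≠ r, the k paths from v to r in these trees are pairwise internally vertex-disjoint.

**Conjecture** (Itai and Rodeh [12]; Zehavi and Itai [16]). Every k-connected graph has k independent spanning trees with any prescribed root.

Menger's theorem provides k disjoint paths from each vertex to r separately. The conjecture says that all these paths can be chosen consistently, so that k parent pointers per vertex describe them. This would be a compact certificate of connectivity for every k. For k = 3, Schmidt computed construction sequences that certify connectivity in linear time [14], and later obtained three independent spanning trees in linear time [15].

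**Previous results.**

- The conjecture was proved for k = 2 by Itai and Rodeh [12], for k = 3 by Cheriyan and Maheshwari [4] and by Zehavi and Itai [16], and for k = 4 by Curran, Lee and Yu [5].
- Huck proved it for planar graphs [9, 11].
- Every k-connected graph on n vertices has Ω(k/log² n) independent spanning trees, by work of Censor-Hillel, Ghaffari, Giakkoupis, Haeupler and Kuhn [2].
- For random graphs, Hollom, Lichev, Mond, Portier and Wang proved an asymptotic version [7]. Draganić, Frankston, Krivelevich, Pokrovskiy and Yepremyan proved the exact version for essentially all densities [6].
- Huck disproved the analogue for directed graphs for k ≥ 3 [10].

The undirected conjecture has remained open for every k ≥ 5; see [3, 13] for accounts from 2026.

**New result.**

**Theorem 1.** Let k ≥ 6.

(a) There is a k-connected graph on k + 169 vertices, with a vertex r, that does not have k independent spanning trees with root r.

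(b) For every n ≥ 2k + 336, there is a k-connected graph on n vertices that does not have k independent spanning trees with any root.

The case k = 5 is the only one left open. We do not settle it, nor the analogous conjecture for edge-connectivity (see [8]).

**Idea of the proof.** We arrange six identical blocks in a ring and join consecutive blocks by two edges. From each block, two paths must leave to the right and two to the left. A planar piece in each block prevents the right-going paths from changing their order, and this leads to a parity contradiction around the ring.

A ring with a parity obstruction of this kind comes from Huck's directed counterexample [10] and its adaptation by Bérczi and Kovács [1]. In a digraph, the arcs dictate which way each path goes. In an undirected graph, a path can escape the obstruction by going the other way round. Our new ingredient is a gadget that makes every such escape cause a collision elsewhere on the ring.

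We use three standard facts:

- In a k-connected graph, any two vertices are joined by k internally disjoint paths (Menger's theorem).
- The icosahedron is 5-connected.
- Two paths drawn in a closed disc must meet if their four ends alternate on its boundary.

## 2. Reduction to one graph

In Section 3 we construct a graph H with vertex set X ∪ {r₀, …, r₅}, where |X| = 168. The six vertices r_i lie outside X and are called *terminals*. Their indices are taken modulo 6.

A *fan at* v ∈ X consists of six paths in H from v, one to each terminal, any two of which share only v.

A *routing* is a choice of a fan P₀(v), …, P₅(v) at every v ∈ X, with P_i(v) ending at r_i, that satisfies the following consistency condition.

> **(C)** If u ∈ X lies on P_i(v), then P_i(u) is the final segment of P_i(v) starting at u.

**Theorem 2.** The graph H has a fan at every vertex of X, but H has no routing.

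*Proof of Theorem 1 from Theorem 2.* Let F be a k-connected graph and let R = {r₀, …, r_{k−1}} be a set of k of its vertices. (In this proof the indices are ordinary integers.) Form G from F and H by identifying the terminals of H with r₀, …, r₅ and joining each of r₆, …, r_{k−1} to every vertex of X. Call this operation *attaching X at R*.

The graph G is k-connected. Indeed, each v ∈ X has k paths to distinct vertices of R that share only v: a fan and k − 6 single edges. After fewer than k vertices are deleted, the rest of F is connected, and each remaining vertex of X still has a path to it.

Suppose G has k independent spanning trees with a root r ∉ X ∪ R. Let v ∈ X. Each of the k tree paths from v to r first leaves X at a vertex of R, which is an internal vertex of that path. Since |R| = k, each path contains exactly one vertex of R, and each vertex of R lies on exactly one path.

For 0 ≤ i ≤ 5, take the tree path from v that contains r_i, and let P_i(v) be its segment from v to r_i. These six segments form a fan in H. Suppose P_i(v) comes from the tree T and contains u ∈ X. Then the path from u to r in T contains r_i, so it is the path that defines P_i(u). Thus (C) holds, contradicting Theorem 2.

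For (a), take F = K_{k+1} and let r be its vertex outside R.

For (b), take F = K_{n−336} and choose disjoint k-sets R and R′ in it. Attach X at R and a second copy X′ at R′. The result is k-connected and does not depend on the order of the two operations. Every vertex lies outside X ∪ R or outside X′ ∪ R′, so the preceding argument excludes every root. ∎

## 3. The graph H

### 3.1 A block

A block B is a set of 28 vertices attached to two terminals, which we call c and d. The terminals do not belong to B.

**The disc.** Let D be the graph on the eleven vertices w₁, …, w₅, u₁, …, u₅, z with edges

$$w_iw_{i+1},\quad u_iu_{i+1},\quad w_iu_i,\quad w_iu_{i+1},\quad zu_i\qquad(i \bmod 5).$$

This is the icosahedron with one vertex deleted. It can be drawn in a closed disc bounded by the cycle w₁…w₅, which we call the *rim*. Rename the rim vertices, in cyclic order, as

$$(w_1,w_2,w_3,w_4,w_5)=(e,\ p,\ x,\ q,\ f).$$

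Join all eleven vertices of D to d.

**The two tubes.** Add three vertices y, g, h and two sets of vertices A = {a₁, …, a₇} and A′ = {b₁, …, b₇}. The following table gives alternative names to vertices already introduced.

| j | −1 | 0 | 8 | 9 | 10 |
|---|---|---|---|---|---|
| a_j | x | p | g | y | q |
| b_j | y | q | h | c | g |

Add the edges

$$a_{-1}a_1,\quad a_0a_1,\quad a_0a_2,\qquad da_1,\quad da_2,\quad da_3,\qquad a_ia_j\quad(1\le i\le7,\ \ i<j\le i+3),$$

and the same edges with b in place of a. Every vertex of A ∪ A′ has degree six.

**Five more edges.** Add yg, yq, yd, gh and hc.

The block is B = V(D) ∪ A ∪ A′ ∪ {y, g, h}. It induces a connected graph. Its *ports* are e and f on the left, and g and h on the right.

### 3.2 The ring

Take six disjoint blocks B_t, for t ∈ ℤ₆, with ports e_t, f_t, g_t, h_t. In B_t, set

$$c=r_t,\qquad d=r_{t-1}.$$

Join the blocks by the following twelve edges, called *links*:

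$$g_te_{t+1},\quad h_tf_{t+1}\quad(t=0,1,2,3,4),\qquad\qquad g_5f_0,\quad h_5e_0.$$

Thus five pairs of links are straight and one pair is crossed. This completes H, with X = B₀ ∪ … ∪ B₅.

Each port π is incident with exactly one link. We write π\* for the other end of that link. The only neighbour of π\* in the block of π is π itself.

The following sketch shows the main connections of a block. It omits d and several edges.

```
 e* -- e [      ] p --[ tube ]-- g ---------------------- g*
         [ disc ] x --[  A   ]-- y --[ tube ]-- c
 f* -- f [      ] q -----------------[  A'  ]-- h ------- h*
```

We will use these complete neighbour lists.

| vertex | neighbours in H |
|---|---|
| p | e, x, u₂, u₃, d, a₁, a₂ |
| x | p, q, u₃, u₄, d, a₁ |
| q | x, f, u₄, u₅, d, a₇, y, b₁, b₂ |
| y | q, g, d, a₆, a₇, b₁ |
| g | y, h, a₅, a₆, a₇, b₇, g\* |
| h | g, c, b₅, b₆, b₇, h\* |

## 4. Every vertex has a fan

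**Lemma 3.** For every vertex v of a block B, there are six paths in H[B ∪ {c, d}] from v to e, f, g, h, c and d, any two of which share only v. If v is a port, one of these paths has length zero.

*Proof.* We use the following paths, and write concatenation by juxtaposition.

- L₁ = p a₂ a₅ g
- L₂ = x a₁ a₃ a₆ y
- L₃ = y b₁ b₃ b₆ c
- L₄ = q b₂ b₅ h
- L₅ = y a₆ a₃ a₂ p e
- L₆ = x u₄ u₅ f

*Vertices of D.* In the icosahedron there are five internally disjoint paths from v to the deleted vertex. They give five paths in D from v to the five rim vertices, sharing only v. Extend the paths ending at p, x and q by L₁, L₂L₃ and L₄, respectively. Add the edge vd.

*Vertices of the tubes.* We first find paths from a_j, where 1 ≤ j ≤ 7, to a₋₁, a₀, d, a₈, a₉ and a₁₀. They will share only a_j and have all internal vertices in A.

For s = 1, 2, 3, follow a_j, a_{j+s}, a_{j+s+3}, … until the index is at least 8. This gives the paths to a₈, a₉ and a₁₀. The other three paths use no index greater than j:

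- For j = 1, take a₁a₋₁, a₁a₀ and a₁d.
- For j = 2, take a₂a₁a₋₁, a₂a₀ and a₂d.
- For j = 3, take a₃a₁a₋₁, a₃a₂a₀ and a₃d.
- For j ≥ 4 and s = 1, 2, 3, follow a_j, a_{j−s}, a_{j−s−3}, … until the index is at most 3. Then append a₁a₋₁, a₂a₀ or a₃d, as appropriate.

The same construction works in A′.

For v ∈ A, the six paths end at x, p, d, g, y and q. Extend those ending at x, p, y and q by L₆, pe, L₃ and L₄, respectively.

For v ∈ A′, the six paths end at y, q, d, h, c and g. Extend those ending at y and q by L₅ and qf, respectively.

*The vertices y, g and h.* Use the following paths.

| target | v = y | v = g | v = h |
|---|---|---|---|
| e | L₅ | g a₅ a₂ p e | (h b₇ b₄ b₁ y) L₅ |
| f | (y a₇ a₄ a₁ x) L₆ | g a₇ q f | h b₅ b₂ q f |
| g | y g | g | h g |
| h | (y q) L₄ | g h | h |
| c | L₃ | g b₇ c | h c |
| d | y d | g y d | h b₆ b₃ d |

∎

**Proposition 4.** There is a fan at every v ∈ X.

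*Proof.* Let v ∈ B_t. Take the paths of Lemma 3 and extend the four that end at ports along their links. We obtain paths from v to r_t, r_{t−1}, the two left ports of B_{t+1}, and the two right ports of B_{t−1}.

In B_{t+1}, continue along the disjoint paths e p a₂ a₅ g and f q b₂ b₅ h c. The second ends at r_{t+1}. Continue the first along its link into B_{t+2}, and then through that connected block to r_{t+2}.

In B_{t−1}, continue along the disjoint paths g a₅ a₂ p e and h b₅ b₂ d. The second ends at r_{t−2}. Continue the first along its link into B_{t−2}, and then through that block to r_{t−3}.

The five blocks used are distinct, and so are the six terminals reached. Hence the paths form a fan. ∎

## 5. There is no routing

Suppose that H has a routing. We call P₀(v), …, P₅(v) the *paths of v*, and say that P_i(v) has *colour* i. Within a block, P_c(v) and P_d(v) denote the paths of v ending at c and d.

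### 5.1 Tight sets

For S ⊆ X, let N(S) be the set of vertices of H outside S that have a neighbour in S. Call S *tight* if |N(S)| = 6.

**Lemma 5.** Let S be tight and let v ∈ S. Each path of v contains exactly one vertex of N(S), and each vertex of N(S) lies on exactly one path of v. On each path, all vertices before its vertex of N(S) lie in S, and no later vertex lies in S.

*Proof.* Each of the six paths ends outside S, and its first vertex outside S belongs to N(S). These six vertices are distinct, so they are all of N(S). As the paths share only v, none contains a second vertex of N(S). A path that returned to S would need such a second vertex in order to leave again. ∎

We say that the path *exits* S at its vertex of N(S).

In every block, the following sets are tight.

| S | N(S) |
|---|---|
| S₁ = V(D) ∖ {p, x, q} | e\*, f\*, d, p, x, q |
| S₂ = S₁ ∪ {p, x} ∪ A | e\*, f\*, d, g, y, q |
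| S₃ = B ∖ {g, h} | e\*, f\*, d, g, c, h |
| B | e\*, f\*, d, g\*, c, h\* |
| {a₃, …, a₇} | a₁, a₂, d, g, y, q |
| {b₃, …, b₇} | b₁, b₂, d, h, c, g |

### 5.2 Paths inside a block

**Lemma 6.** The six paths of a₁ begin with

$$a_1a_{-1},\qquad a_1a_0,\qquad a_1d,\qquad a_1a_2a_5a_8,\qquad a_1a_3a_6a_9,\qquad a_1a_4a_7a_{10}.$$

The same holds with b in place of a.

*Proof.* The vertex a₁ has exactly six neighbours: a₋₁, a₀, d, a₂, a₃ and a₄. Each is therefore the second vertex of one path of a₁.

Consider j = 2, 3, …, 7 in turn. The path that has reached a_j must continue, since a_j is not a terminal. All neighbours of a_j other than a_{j+3} already lie on the initial segments determined so far. So this path continues to a_{j+3}. The proof for b₁ is identical. ∎

**Lemma 7.** Let v ∈ {e, f}. Let U, M and W be the paths of v that exit S₁ at p, x and q, respectively. Then:

1. M = P_c(v), and M contains a₃, y and b₃.
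2. U exits B at g\*, and W exits B at h\*.

*Proof.* The other three paths of v contain e\*, f\* and d. These three vertices belong to both N(S₂) and N(S₃). By Lemma 5, the paths U, M, W therefore exit S₂ at g, y, q in some order, and they exit S₃ at g, c, h in some order.

After x, the path M cannot return to S₁. It also cannot use p, q or d, which lie on other paths of v. So its next vertex is a₁. Similarly, the vertex after p on U is a₁ or a₂, and hence is a₂.

By (C), the segment of M starting at a₁ is a path of a₁. It avoids x = a₋₁, p = a₀, d, a₂ and q = a₁₀. By Lemma 6 it begins a₁a₃a₆y. Thus M exits S₂ at y. Since W contains q, it exits S₂ at q, and so U exits S₂ at g.

After y, the path M cannot return to S₂ or use q, g or d. So its next vertex is b₁. After q, the path W cannot return to S₂ or use y, d or b₁. So its next vertex is b₂.

The segment of M starting at b₁ is therefore a path of b₁ avoiding y = b₋₁, q = b₀, d, b₂ and g = b₁₀. By Lemma 6 it is b₁b₃b₆c. This proves (1).

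Now U contains g and M contains c, so W exits S₃ at h. The path of v that exits B at g\* must contain g, so it is U. Likewise, the path that exits B at h\* is W. ∎

The next lemma provides the collision that will force the directions of the paths.

**Lemma 8.** If v ∈ {e, f} and v′ ∈ {g, h}, then P_c(v) and P_d(v′) have a common vertex in B.

*Proof.* By Lemma 7, it suffices to show that P_d(v′) contains a₃, y or b₃.

Since d ∈ N(B), Lemma 5 shows that this path stays in B until it reaches d. Neither g nor h is adjacent to d. Hence its first vertex outside {g, h} belongs to

$$\{y,\ a_5,\ a_6,\ a_7,\ b_5,\ b_6,\ b_7\}.$$

If this vertex is y, we are done.

Suppose it is a_j. By (C), the rest of the path is P_d(a_j). The set {a₃, …, a₇} is tight and has d as a neighbour, so P_d(a_j) stays in this set until it reaches d. The only vertex of the set adjacent to d is a₃. Hence the path contains a₃.

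If the vertex is b_j, the same argument shows that the path contains b₃. ∎

The following lemma says that right-going paths cannot change their order.

**Lemma 9.** The path of e that exits B at h\* meets P_c(f) in B. The path of f that exits B at g\* meets P_c(e) in B.

*Proof.* By Lemma 7, the first two paths begin with an e–q path and an f–x path in D. The vertices e, x, q, f occur on the rim in this cyclic order, so these paths meet.

The other two paths begin with an f–p path and an e–x path in D. The vertices e, p, x, f occur on the rim in this cyclic order, so these paths also meet. ∎

### 5.3 The directions are forced

For a port π of B_t, let κ(π) be the colour of the unique path of π that exits B_t at π\*.

Let v be any vertex of B_t. The path of v that exits B_t at π\* does so along the edge ππ\*. By (C), its colour is κ(π). In particular, this colour does not depend on v.

The paths of colours t and t − 1 exit B_t at their terminals. Therefore

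$$\{\kappa(e_t),\kappa(f_t),\kappa(g_t),\kappa(h_t)\}=\{t+1,\ t+2,\ t+3,\ t+4\}.$$

We say that κ(e_t) and κ(f_t) *go left* in B_t, and that κ(g_t) and κ(h_t) *go right* in B_t.

**Lemma 10.** Let v ∈ B_t.

1. If i goes right in B_t, then P_i(v) contains e_i or f_i.
2. If i goes left in B_t, then P_i(v) contains g_{i+1} or h_{i+1}.

*Proof.* No colour can go right in B_s and left in B_{s+1}. Otherwise, by (C), a path of that colour starting in B_s would leave B_s and return to it, contrary to Lemma 5.

Suppose P_i(v) contains a vertex of a block B_s in which i goes right. By (C), it also contains a left port of B_{s+1}. If s + 1 = i, statement (1) follows. Otherwise i ∉ {s, s + 1}, so i goes left or right in B_{s+1}. By the first paragraph it goes right. Starting at s = t and repeating this step proves (1).

Suppose instead that P_i(v) contains a vertex of a block B_s in which i goes left. Then it contains a right port of B_{s−1}. If s − 1 = i + 1, statement (2) follows. Otherwise i ∉ {s − 2, s − 1}, and by the first paragraph i goes left in B_{s−1}. Repeating this step proves (2). ∎

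**Lemma 11.** The colours that go right in B_t are t + 1 and t + 2.

*Proof.* Let i ∈ {t + 1, t + 2, t + 3}, and suppose that i goes left and i + 1 goes right in B_t. Take v ∈ B_t. By Lemma 10, P_{i+1}(v) contains a left port of B_{i+1}, and P_i(v) contains a right port of B_{i+1}.

In that block, c = r_{i+1} and d = r_i. By (C) and Lemma 8, the two paths meet in B_{i+1}. Since i + 1 ≠ t, they meet at a vertex other than v, a contradiction.

So, in the list t + 1, t + 2, t + 3, t + 4, no left-going colour is immediately followed by a right-going colour. Exactly two of the four colours go right, so they are the first two. ∎

### 5.4 The parity contradiction

By Lemma 11, each block B_t has one of two types:

- It is *high* if κ(g_t) = t + 2 and κ(h_t) = t + 1.
- It is *low* if κ(g_t) = t + 1 and κ(h_t) = t + 2.

Take v ∈ B_t. The paths P_{t+1}(v) and P_{t+2}(v) enter B_{t+1} at its two left ports, and they do not meet in B_{t+1}. The first ends at the terminal c = r_{t+1} of that block. The colour t + 2 of the second goes right in B_{t+1}, by Lemma 11. Condition (C) and Lemma 9 now give the following.

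- If P_{t+2}(v) enters at e_{t+1}, it cannot leave along the link at h_{t+1}. So κ(g_{t+1}) = t + 2, and B_{t+1} is low.
- If P_{t+2}(v) enters at f_{t+1}, it cannot leave along the link at g_{t+1}. So κ(h_{t+1}) = t + 2, and B_{t+1} is high.

For t = 0, …, 4 the links are straight, so P_{t+2}(v) enters at e_{t+1} exactly when B_t is high. Hence B_t and B_{t+1} have different types. After five such changes, B₀ and B₅ have different types.

For t = 5 the links are crossed, so P_{t+2}(v) enters at f₀ exactly when B₅ is high. Hence B₅ and B₀ have the same type.

This contradiction shows that H has no routing. Together with Proposition 4, it proves Theorem 2, and therefore Theorem 1. ∎
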